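\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Mm}{\mathfrak{M}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Compactness without an area bound]{Compactness of free boundary minimal hypersurfaces without an area bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider embedded free boundary minimal hypersurfaces whose $p$-th Jacobi eigenvalue is bounded below, in a compact manifold of dimension at most six with mean convex boundary. We assume no area bound and no sign on the interior curvature. Any sequence of them subconverges, away from at most $p-1$ points, to a smooth lamination. The limit is compact and the convergence is smooth and one-sheeted, unless the metric is a $C^2$ limit of conformal metrics that admit a compact stable hypersurface. The main tool is a closing theorem for measured minimal laminations, valid in every dimension.
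\end{abstract}

\maketitle

\section{Introduction}

Let $(\Nn^{n+1},g)$, $n\geq2$, be a compact connected Riemannian manifold whose boundary may be empty. We write $\Mm(g)$ for the class of compact, connected, properly embedded minimal hypersurfaces that meet $\de\Nn$ orthogonally along their (possibly empty) boundary. If $\lambda_1\leq\lambda_2\leq\dots$ are the eigenvalues of the second variation of area, we set
\[
\Mm_p(\mu):=\{M\in\Mm(g)\ |\ \lambda_p(M)\geq-\mu\},\qquad p\geq1,\ \mu\geq0 .
\]
Thus $\Mm_{I+1}(0)$ consists of the elements of Morse index at most $I$. Let $\widetilde M$ be $M$ if $M$ is two-sided, and its two-sided double cover otherwise. We call $M$ \emph{stable} if $\lambda_1(\widetilde M)\geq0$. This implies $\lambda_1(M)\geq 0$, so the convention only weakens a hypothesis of non-existence of stable hypersurfaces. To keep limits proper we use the condition
\begin{center}
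$(\mathbf C)$\quad $\de\Nn$ is weakly mean convex and none of its components is minimal.
\end{center}

Our point of departure is the compactness theorem of Ambrozio, Carlotto and Sharp (see \cite{ACS16} for $\de\Nn=\emptyset$).

\begin{thm}[Cf. \cite{ACS18}, Theorems 2 and 5]\label{thm:acs}
Let $2\leq n\leq6$ and assume $(\mathbf C)$. A sequence in $\Mm_p(\mu)$ with bounded area subconverges smoothly and graphically, away from at most $p-1$ points, to some $M\in\Mm_p(\mu)$. If the multiplicity is one, the convergence is smooth everywhere. Otherwise $M$ is stable.
\end{thm}

In particular, when there are no stable hypersurfaces, bounds on $\lambda_p$ and on the area give smooth compactness \cite[Corollary 7]{ACS18}. Later work treated improper limits \cite{GWZ18,Wan19} and bubbling \cite{ABCS18}, always under the area bound. In dimension three, Chodosh, Ketover and M\'aximo \cite{CKM17} and Carlotto and Franz \cite{CF20} showed that the index controls the area under positivity assumptions on the scalar curvature. There the curvature forces complete stable surfaces to be compact. For a general metric the limit is a lamination whose leaves may all be non-compact, and a hypothesis on compact hypersurfaces gives no direct information about such leaves.

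We show that compact stable hypersurfaces are nevertheless responsible for every loss of compactness, provided nearby metrics are taken into account. Laminations and transverse measures are defined in Section \ref{sec:setup}.

\begin{thm}\label{thm:main}
Let $2\leq n\leq5$ and assume $(\mathbf C)$. Every sequence $\{M_k\}\subset\Mm_p(\mu)$ subconverges smoothly, away from a set $\Yy$ of at most $p-1$ points, to a free boundary minimal lamination $\Ll$ of $\Nn$, which is smooth also at $\Yy$. Moreover, at least one of the following holds:
\begin{enumerate}[i)]
\item $\Ll$ is an element of $\Mm_p(\mu)$ and the convergence is smooth and one-sheeted everywhere;
\item $\Mm(g)$ has a stable element;
\item there are smooth functions $f_j\to0$ in $C^2(\Nn)$ and stable $\Sigma_j\in\Mm(e^{2f_j}g)$, with areas tending to infinity, that converge in Hausdorff distance to a sublamination of $\Ll$.
\end{enumerate}
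The same is true for $n=6$ and $p=1$.
\end{thm}

The third alternative comes from the following closing theorem, which has no restriction on the dimension.

\begin{thm}\label{thm:closing}
Let $\Ll\neq\Nn$ be a free boundary minimal lamination without compact leaves that carries a non-zero transverse measure. Then there are smooth functions $f_j\to0$ in $C^2(\Nn)$ and stable $\Sigma_j\in\Mm(e^{2f_j}g)$, with areas tending to infinity, that converge in Hausdorff distance to a sublamination of $\Ll$.
\end{thm}

Call $g$ \emph{robustly unstable} if $\Mm(e^{2f}g)$ has no stable element for any smooth $f$ with $\|f\|_{C^2}$ small enough.

\begin{cor}\label{cor:comp}
Let $2\leq n\leq5$, assume $(\mathbf C)$, and let $g$ be robustly unstable. Then $\Mm_p(\mu)$ is compact for smooth one-sheeted convergence. In particular its elements have bounded area and finitely many diffeomorphism types. If, in addition, no $M\in\Mm(g)$ has a non-trivial Jacobi field on $\widetilde M$, then $\Mm_p(\mu)$ is finite.
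\end{cor}

So any $C^2$-open condition that excludes compact stable hypersurfaces makes the index control the area. The non-degeneracy assumption in the last sentence is generic by \cite[Theorem 9]{ACS18}. The following special case extends the compactness theorem of \cite{CF20} beyond $n=2$.

\begin{cor}\label{cor:ric}
Let $2\leq n\leq5$ and assume $(\mathbf C)$. Then $\Mm_p(\mu)$ is compact if either
\begin{enumerate}[i)]
\item $\Ric\geq0$ and $\de\Nn$ is non-empty and strictly convex, or
\item $\Ric>0$ and $\de\Nn$ is weakly convex or empty.
\end{enumerate}
\end{cor}

\begin{rmk}
Some hypothesis on stable hypersurfaces is needed, even in Euclidean space. For small $a$ the domain $\{(|z_1|-1)^2+(|z_2|-1)^2\leq a^2\}\subset\mathbb C^2$ is strictly mean convex. Its subsets $\{z_1^k\bar z_2\in(0,\infty)\}$ are orthogonal to the boundary and have unbounded area. They are minimal, since each of their points is fixed by a symmetry reversing the normal. They are stable, since rotation of $z_2$ gives a positive Jacobi field.
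\end{rmk}

\begin{rmk}
One would like to have Corollary \ref{cor:comp} for $n\leq6$, assuming only that $\Mm(g)$ itself has no stable element. We fall short of this in two respects.

First, we do not know whether alternative iii) can occur without ii). The metrics left undecided form a nowhere dense set in the $C^2$ topology. Indeed, a small conformal change makes a stable hypersurface strictly stable, and strictly stable hypersurfaces persist under $C^2$-small changes of metric by the implicit function theorem. So these metrics lie in the frontier of an open set.

Second, for $n=6$ and $p>1$ we would need Theorem \ref{thm:flat}(b) below in $\R^7$. The restriction $n\leq5$ is used nowhere else.
\end{rmk}

Several ideas in the proof of Theorem \ref{thm:closing} have older sources. Replacing a transverse measure by integer weights is standard for branched surfaces \cite{FO84}. Ordered minimisers are central in the work of Moser \cite{Mos86} and Bangert \cite{Ban89}. Summability of the gaps is the starting point of Denjoy's theorem \cite{Den32}. Closing an invariant set by a $C^2$-small perturbation is in the spirit of \cite{FR15}. The estimate that combines them is the following. Because the gaps have finite volume, moving a leaf by at most $C\delta$ inside a gap saves only $o(\delta^2)$ in area. A conformal factor of $C^2$ norm $\eps$ can charge $c\eps\delta^2$ for entering the middle of the gap.

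Section \ref{sec:setup} contains the preliminaries. In Section \ref{sec:approx} we approximate a measured lamination by compact hypersurfaces, and in Section \ref{sec:closing} we deform these to prove Theorem \ref{thm:closing}. Section \ref{sec:limit} constructs the limit lamination. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proof}.

\section{Setup and preliminaries}\label{sec:setup}

\subsection{Stability and curvature estimates}
The second variation of a two-sided immersed free boundary minimal hypersurface $L$ with unit normal $N$ is
\[
Q^L(\phi)=\int_L\big(|\nabla\phi|^2-(\Ric(N,N)+|A|^2)\phi^2\big)-\int_{\de L}\mathrm{II}(N,N)\phi^2,
\]
where $\mathrm{II}\geq0$ for convex $\de\Nn$. For non-compact $L$, the inequality $\lambda_1(L)\geq-\mu$ refers to compactly supported $\phi$, which need not vanish on $\de\Nn$. It passes to smooth pointed limits, and also to covers \cite{FCS80}.

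\begin{thm}\label{thm:flat}
A connected, two-sided, stable minimal immersion of an $n$-manifold is totally geodesic in each of the following cases.
\begin{enumerate}[(a)]
\item It is complete in $\R^{n+1}$ and $2\leq n\leq6$ \cite{FCS80,CL24,CLMS24,Maz24,HLW26}.
\item It lies in $\R^{n+1}\setminus\{0\}$, every divergent path of finite length tends to $0$, and $2\leq n\leq5$ \textup{(\cite{GL86} for $n=2$, \cite[Theorem 1.1]{HW26} for $n\geq3$)}.
\end{enumerate}
\end{thm}

By reflection, both statements hold for free boundary immersions in a half-space. Part (a) and the usual point-picking argument give the following estimate for $n\leq6$. If $L$ is two-sided and $\lambda_1\geq-\mu$ on a relatively compact intrinsic ball of radius $r\leq1$ about $x$, then
\begin{equation}\label{eq:curv}
|A|(x)\leq C(\Nn,g,\mu)/r .
\end{equation}

\subsection{Laminations and boxes}\label{subs:boxes}
A \emph{free boundary minimal lamination} is a non-empty compact set $\Ll\subset\Nn$ partitioned into \emph{leaves}. The leaves are complete, connected, injectively immersed minimal hypersurfaces $L$, with $\de L=L\cap\de\Nn$, orthogonal to $\de\Nn$, and with uniformly bounded curvature. Locally they form a closed family of disjoint graphs, called \emph{plaques}, over a ball or half-ball.

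Near $\Ll$ choose a smooth vector field $\xi$, defined up to sign, that is uniformly close to the unit normals of the leaves. Near $\de\Nn$, in Fermi coordinates $(x',t)$, we take $\xi$ tangent to the level sets of $t$ and independent of $t$. The orbits of $\xi$ are the \emph{fibres}. We measure length on them by the flow parameter, and write $x+s$ for the point at signed distance $s$ from $x$.

A \emph{box} is a chart $(y,s)$ in which $\xi=\pm\de_s$ and the plaques are graphs $s=z(y)$ over a ball or half-ball $D$. At $\de\Nn$ we take $t$ as one of the coordinates $y$. A graph is then orthogonal to $\de\Nn$ exactly when $\de_tz=0$.

The area element of a hyperplane with slope $v$ over $\xi^\perp$ is $\sqrt{1+|v|^2}$ times that of its projection. Replace this factor, for $|v|\geq1$, by a radial function of $v$ so that the result is smooth, with Hessian bounded above and below by positive constants. In a box the modified area of a graph is $\int a(y,z,Dz)\,dy$, where $a$ is uniformly convex in $Dz$ and has quadratic growth. It is the true area for slopes less than one, and it does not depend on the box. Let $\Hh(z)=-\operatorname{div}a_p+a_z$ be its Euler--Lagrange operator.

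At $\de\Nn$ the integrand is even in $\de_tz$. Even reflection therefore turns the free boundary problem into an interior one with Lipschitz coefficients, and the estimates and maximum principles used below hold up to $\de\Nn$. For instance, the Harnack and Schauder estimates give, for plaques $z<z'$ and $D'\Subset D$,
\begin{equation}\label{eq:harnack}
\|z'-z\|_{C^2(D')}\leq C\inf_{D'}(z'-z).
\end{equation}

A \emph{gap} is a component of the complement of $\Ll$ in a fibre. Fix $d_0>0$ much smaller than the size of the boxes. Let $d(x)$ be the distance from $x$ to $\Ll$ along the fibre, truncated at $d_0$ and equal to $d_0$ where it is undefined. The function $d$ is Lipschitz on $\Nn$.

\subsection{Transverse measures}
A \emph{transverse measure} $\nu$ assigns to each fibre a locally finite measure, concentrated on $\Ll$ and invariant under sliding along plaques. Its support is a sublamination. A leaf containing an atom has finitely many plaques in each box, so it is compact.

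\begin{lem}\label{lem:measure}
Let $L$ be a leaf of $\spt\nu$.
\begin{enumerate}[(a)]
\item If the plaques of $L$ are not isolated in $\spt\nu$, then $\widetilde L$ is stable.
\item If $\spt\nu$ has no compact leaf, the closure of $L$ carries a non-zero transverse measure.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Coorient $\widetilde L$ so that $\nu((x,x+s])>0$ for all $s>0$. Over a compact domain of $\widetilde L$, and for small $\tau>0$, let $w_\tau(x)$ be the least $s$ with $\nu((x,x+s])\geq\tau$. By invariance, the graph of $w_\tau$ is made of plaques. Thus $w_\tau$ is a single-valued positive solution, and it tends to zero with $\tau$. By \eqref{eq:harnack}, normalised limits give a positive Jacobi field satisfying the linearised boundary condition. This implies stability.

(b) This is Plante's argument \cite{Pla75}. Cover $\spt\nu$ by finitely many boxes. In each, label a plaque by the measure of the plaques below it. There are no atoms, so at most two plaques of $\spt\nu$ in a box have the same label. On overlaps, labels are related by finitely many maps $m\mapsto\pm m+c$. Hence the number of plaques reached from a given one by chains of length $R$ grows at most polynomially in $R$. Along suitable $R\to\infty$, the normalised counting measures on these sets converge to a transverse measure on $\overline L$.
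\end{proof}

\section{Compact hypersurfaces carried by a measured lamination}\label{sec:approx}

Let $\Ll$ be as in Theorem \ref{thm:closing}. Replace it by a smallest non-empty sublamination of the support of the measure, so that every leaf is dense. By Lemma \ref{lem:measure}(b), $\Ll$ carries a transverse measure $\nu$. This measure has full support and no atoms, so no plaque is isolated. The frontier of $\Ll$ is a non-empty sublamination, hence equals $\Ll$. Thus $\Ll$ is nowhere dense in each fibre. We keep this setting in the present section and the next.

\begin{prop}\label{prop:approx}
There are integers $Q_j\to\infty$ and compact, two-sided, properly embedded hypersurfaces $S_j$, orthogonal to $\de\Nn$, such that:
\begin{enumerate}[(a)]
\item in a fixed finite family of boxes, $S_j$ is a union of graphs whose $C^2$ distance from plaques tends to zero uniformly;
\item $Q_j^{-1}\#(S_j\cap I)-\nu(I)\to0$, uniformly over fibre segments $I$ of length at most $d_0$.
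\end{enumerate}
\end{prop}

\begin{proof}
A \emph{block} is the union of the plaques of a box that lie between two given gaps, over a closed ball or half-ball $\overline D$. Choose blocks $P_1,\dots,P_q$ and functions $\chi_b\geq0$ with compact support in their bases $D_b$. We require that $\de_t\chi_b=0$ on $\de\Nn$, and that each point of $\Ll$ lies in some $P_b$ over $\{\chi_b>0\}$.

Let $\tau>0$ be smaller than the lengths of the gaps bounding the blocks. Call a gap \emph{wide} if its length is at least $\tau$. The closed fibre segments between consecutive wide gaps are \emph{clusters}. Since $\Ll$ is nowhere dense, their lengths, and hence their measures, tend to zero uniformly as $\tau\to0$. A block that meets a cluster $K$ contains $K\cap\Ll$.

Cut each block along those gaps that are wide over some point of its base. By \eqref{eq:harnack} this gives finitely many sub-blocks, of measures $c_1,\dots,c_l>0$. Approximate a basis of the rational span of the $c_i$ by rational numbers. This yields a $\mathbb Q$-linear map $\pi$ from that span to $\mathbb Q$ with $|\pi(c_i)-c_i|\leq\tau c_i$. Take $Q\geq1/\tau$ so that every $Q\pi(c_i)$ is an even integer, and select $Q\pi(c_i)$ distinct plaques in the $i$-th sub-block.

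If $P_b$ meets a cluster $K$, then $K\cap\Ll$ is a union of sub-blocks of $P_b$. So the selected plaques of $P_b$ meet $K$ in points $x^b_1<\dots<x^b_k$, where $k=Q\pi(\nu(K))$ does not depend on $b$. Put
\[
x_i=\sum_b\chi_bx_i^b\Big/\sum_b\chi_b,
\]
the sums being over the blocks that meet $K$. These are $k$ distinct points of $K$, independent of the orientation of the fibre. Let $S$ be the set of all such points.

The rule that matches $x^b_i$ with $x^{b'}_i$ can be stated without clusters: list in order the selected points of $P_b$ and of $P_{b'}$ in the part of the fibre common to both blocks. This rule does not change under a small motion of the fibre. Also $\chi_b$ vanishes near the fibres at which $P_b$ ends. Hence $S$ is locally a smooth weighted average of matched plaques. It is compact and embedded, and it satisfies the Neumann condition at $\de\Nn$. Each sub-block has an even number of selected plaques, so directing $x_{2i-1}$ and $x_{2i}$ towards each other coorients $S$.

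Now let $\tau\to0$. Matched plaques pass through a common cluster, so they are $C^2$ close by \eqref{eq:harnack}. The weights have bounded derivatives, and (a) follows. Each cluster satisfies $|Q^{-1}\#(S\cap K)-\nu(K)|\leq\tau\nu(K)$. A segment $I$ cuts at most two clusters, and (b) follows.
\end{proof}

\section{A closing theorem for measured minimal laminations}\label{sec:closing}

We now prove Theorem \ref{thm:closing}. Fix $\eps\in(0,1)$, and let $\delta>0$ be small depending on $\eps$. Constants $c,C$ depend only on $(\Nn,g)$, $\Ll$ and the boxes.

\subsection{The variational problem}
By mollifying a function of $d$ we obtain a smooth $\varphi_\delta:\Nn\to[0,1]$ that vanishes on $\{d\leq\delta/2\}$, equals one on $\{d\geq\delta\}$, and satisfies $|\nabla^i\varphi_\delta|\leq C\delta^{-i}$ for $i=1,2$. Set
\[
f=\eps\delta^2\varphi_\delta,\qquad\omega=\eps\delta\varphi_{4\delta},\qquad\kappa=20\delta,\qquad\theta(\delta)=\operatorname{vol}\{0<d<\kappa\}.
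\]
Then $\|f\|_{C^2}\leq C\eps$, and $\theta(\delta)\to0$ as $\delta\to0$. We shall find a stable hypersurface for the metric $e^{2f/n}g$, whose area element is $e^f$ times that of $g$. The weight $\omega$ is auxiliary.

Let $\eta>0$, let $j$ be large depending on $\delta$, and put $S=S_j$ and $J=\lceil\eta Q_j\rceil$. For $y\in S$, let $\psi^+(y)$ be the smaller of $\kappa$ and the distance from $y$ to the $J$-th point of $S$ above it on the fibre. If there is no such point, $\psi^+(y)=\kappa$. Define $-\psi^-(y)$ in the same way, looking downwards. Locally, $\psi^+$ and $-\psi^-$ are minima of two smooth positive functions.

For $h\in H^1(S)$ with $\psi^-\leq h\leq\psi^+$, write $z(y)=y+h(y)$ and define
\[
\mathcal E(h)=\int_Se^{f(z)}a(y,h,Dh)+\int_S\Big|\int_0^{h(y)}\omega(y+s)\rho(y,s)\,ds\Big| .
\]
Here $a$ is the modified area integrand, and $\rho$ is the Jacobian of $(y,s)\mapsto y+s$. So the second term, the \emph{penalty}, is the $\omega$-weighted volume swept out. It depends smoothly on $h$ because $\omega=0$ near $S$. Minimisers exist by the direct method, and they are continuous by De Giorgi's theorem.

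The obstacles are made of sheets of $S$ and of their translates by $\pm\kappa$. These graphs satisfy the Neumann condition, and $|\Hh|\leq C\delta$ on them by Proposition \ref{prop:approx}(a). Also $|\nabla f|+\omega\leq C\delta$. We use the Lewy--Stampacchia inequality \cite[Chapter 4]{Tro87}: the Euler--Lagrange expression of a minimiser vanishes off the contact set, and is bounded on it by that of the graph $\psi$ being touched. (For each $\psi$, test with $(1-|\psi-h|/\sigma)_+$ times a cut-off and let $\sigma\to0$.)

A minimiser is thus a bounded weak solution of a uniformly elliptic scalar equation with natural growth and right-hand side $O(\delta)$. It has a uniform $C^{1,\alpha}$ bound \cite[Chapter 4]{LU68}. Subtracting the equation for the sheet of $S$ and applying linear estimates, we obtain
\begin{equation}\label{eq:reg}
|\Hh(z)|\leq C\delta,\qquad\|h\|_{C^{1,\alpha}}\leq C\delta .
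\end{equation}
In particular $a$ is the true area integrand on the graph of $h$.

\subsection{The constraints are not active}

\

\medskip
\noindent\textbf{Claim 1:} If $\delta$ is small enough, there is $\eta>0$ such that, for all large $j$, every minimiser satisfies $d(z)<\frac32\delta$ and $|h|<15\delta$ on $S$.

\medskip
\noindent\textbf{Claim 2:} For such $\delta$ and $\eta$, and all large $j$, every minimiser satisfies $\psi^-<h<\psi^+$.

\medskip
\noindent\textbf{Proof of Claim 1:}
Otherwise, along a subsequence, there are $\eta_j\to0$, minimisers $h_j$, and points $y_j\in S_j$ where the claim fails. We may assume $y_j\to x\in\Ll$. For any $y\in S_j$, the segment from $y$ to $y+h_j(y)$ contains at most $J+1$ points of $S_j$. By Proposition \ref{prop:approx}(b),
\begin{equation}\label{eq:null}
\sup_{y\in S_j}\nu([y,y+h_j(y)])\to0 .
\end{equation}
Since $\nu$ has full support and $|h_j(y_j)|\geq\delta$, the point $x$ is an endpoint of a gap.

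Let $L$ be the leaf through $x$. No plaque is isolated, so $L$ has a gap on exactly one side, which we call positive. In particular $L$ is two-sided, and it is stable by Lemma \ref{lem:measure}(a). Let $u:L\to(0,d_0]$ be the length of that gap, truncated at $d_0$. The points $x'+s$, with $x'\in L$ and $0<s<\frac12\min(u(x'),\kappa)$, are all distinct and lie in $\{0<d<\kappa\}$. Hence
\begin{equation}\label{eq:sum}
\int_L\min(u,\kappa)\leq C\theta(\delta).
\end{equation}

Let $D\subset L$ be a compact connected domain containing $x$. For large $j$, the graph of $u/2$ over $D$ misses $S_j$. The point $y_j$ is the $k_j$-th point of $S_j$ below this graph, where $k_j=o(Q_j)$. Take the $k_j$-th point below the graph on every fibre over $D$. By Proposition \ref{prop:approx}, this gives an embedded single-valued sheet of $S_j$ that converges to $D$ in $C^2$.

By \eqref{eq:reg} and a diagonal argument, $h_j\to h$ in $C^1_{\rm loc}(L)$, and $h$ satisfies \eqref{eq:reg}. By \eqref{eq:null}, $0\leq h\leq\min(u,\kappa)$. Subtract the equation for $L$ from that for $h$ and test with $h$ times the square of a cut-off. Together with \eqref{eq:sum}, this gives
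\[
\int_L(h^2+|Dh|^2)\leq C\delta\int_Lh\leq C\delta\,\theta(\delta).
\]
Since $h+|Dh|\leq C\delta$, it follows that
\begin{equation}\label{eq:cubic}
\int_L(h+|Dh|)^3\leq C\delta^2\theta(\delta).
\end{equation}

For graphs $w$ over $L$, expand
\[
a(\cdot,w,Dw)=a(\cdot,0,0)+\ell(w)+\tfrac12q(w)+R(w),\qquad|R(w)|\leq C(|w|+|Dw|)^3,
\]
with $\ell$ linear and $q$ quadratic in $(w,Dw)$. By minimality of $L$, $\int_L\ell(w)=0$ for compactly supported $w$. By stability and completeness, $\int_Lq(w)\geq0$ for all $w\in H^1(L)$. For $0\leq w\leq h$ with bounded gradient, put
\[
W(w)=\big(e^{f(\cdot+w)}-1\big)a(\cdot,w,Dw)+\int_0^w\omega\rho\,ds,\qquad\text{so that}\quad0\leq W(w)\leq C\delta w .
\]

Let $\zeta:L\to[0,1]$ be a cut-off with compact support. The function $(1-\zeta)h_j$ is admissible, because $\psi^-<0<\psi^+$. Compare it with $h_j$ and pass to the limit. The linear terms differ by $\int_L\ell(\zeta h)=0$, so
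\[
\int_L\big(\tfrac12q+R+W\big)(h)\leq\int_L\big(\tfrac12q+R+W\big)\big((1-\zeta)h\big).
\]
Let $\zeta\uparrow1$ with $|D\zeta|\leq1$. The right-hand side tends to zero, since $h\in H^1(L)\cap L^1(L)$. By \eqref{eq:cubic},
\begin{equation}\label{eq:key}
\int_LW(h)\leq C\delta^2\theta(\delta).
\end{equation}

On $L$ we have $d(z)=\min(h,u-h)$. This function and $h$ are $C\delta$-Lipschitz, by \eqref{eq:harnack} and \eqref{eq:reg}. At $x$, either $d(z)\geq\frac32\delta$ or $h\geq15\delta$. So on a ball of radius $c$ about $x$, either $d(z)\geq\delta$ or $h\geq10\delta$. In the first case $f(z)=\eps\delta^2$ on that ball. In the second, $u\geq10\delta$, so $\omega=\eps\delta$ at all heights $s\in[4\delta,6\delta]$. In both cases
\[
\int_LW(h)\geq c\eps\delta^2 .
\]
This contradicts \eqref{eq:key} as soon as $C\theta(\delta)<c\eps$.

\medskip
\noindent\textbf{Proof of Claim 2:}
Fix a leaf $L_0$ that borders a gap of length at least $d_1>0$ at some point. We may assume $\kappa<d_1$.

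Suppose, along a subsequence, that $h_j(y_j)=\psi_j^+(y_j)$; the lower obstacle is treated in the same way. Let $L$ be the leaf through a limit of the $y_j$, and $\hat L$ its universal cover. The sheets of $S_j$ through $y_j$ converge to $\hat L$, and we obtain limits $h$ and $\psi^\pm$ on $\hat L$. Where $\psi^+<\kappa$, the graph of $\psi^+$ is made of plaques, and the segment from $x$ to $x+\psi^+(x)$ has measure $\eta$.

The set $Z=\{h=\psi^+\}$ is closed and non-empty, and $0<\psi^+\leq15\delta<\kappa$ on $Z$ by Claim 1. Near a point of $Z$, the graphs of the $h_j$ lie where $f=\omega=0$, and they do not touch the lower obstacle. Downward variations are therefore admissible, so $h$ is a subsolution of $\Hh=0$. It touches the solution $\psi^+$ from below, and the strong maximum principle shows that $Z$ is open. Hence $\psi^+\leq15\delta$ on all of $\hat L$.

The strip between $\hat L$ and the graph of $\psi^+$ has measure $\eta>0$, and $L_0$ is dense. So $L_0$ meets the interior of the strip. Since leaves do not cross, every path in $L_0$ from such a point can be followed inside the strip. Follow one that ends at the gap of length at least $d_1$. Both faces of the strip lie in $\Ll$, so this gap is contained in a fibre segment of length at most $15\delta<d_1$. This contradiction proves the claim.

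\subsection{Embeddedness and conclusion}
Fix $\delta$, $\eta$ and $j$ as in the claims, and let $h$ be a minimiser. Since $\Ll$ is nowhere dense and $\delta$ is small, the points of $S$ on a fibre fall into finite groups, of diameter less than $d_0$, that are more than $2\kappa$ apart. Orient the fibre and let $y_1<\dots<y_k$ be a group. Replace $z(y_1),\dots,z(y_k)$ by their non-decreasing rearrangement. The result depends neither on the orientation nor on the grouping. Locally it is given by maxima and minima of $C^1$ functions, so it defines a Lipschitz function $h^*$ on $S$.

The constraints read
\[
\max(y_i-\kappa,\,y_{i-J})\leq z(y_i)\leq\min(y_i+\kappa,\,y_{i+J}),
\]
with undefined terms omitted. Both bounds are non-decreasing in $i$, so $h^*$ is admissible. The union of the graphs, counted with multiplicity, has not changed. Hence neither has the first term of $\mathcal E$. In a box, the penalty is the integral over the base of $\sum_i|\Omega(z(y_i))-\Omega(y_i)|$, where $\Omega$ is a primitive along the fibre of $\omega$ times the volume density. As $\Omega$ is non-decreasing, rearrangement does not increase this sum. Therefore $h^*$ is also a minimiser.

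By Claim 2, the constraints are inactive for $h^*$. By Claim 1, $\omega$ vanishes near its graph, so the penalty is constant under small variations. Thus $z^*:S\to\Nn$ is a smooth, two-sided, stable free boundary minimal immersion for $e^{2f/n}g$.

The sheets of $z^*$ are ordered, so by the strong maximum principle two sheets that meet coincide locally. The image is therefore properly embedded, and $z^*$ is a covering onto it. Let $\Sigma$ be a component of the image. As $S$ is two-sided, the covering over $\Sigma$ factors through $\widetilde\Sigma$. Test functions lift, so $\Sigma$ is stable.

Finally let $\eps,\delta\to0$. In each box, $\Sigma$ consists of graphs that approach plaques. So every Hausdorff limit of the $\Sigma$ is a sublamination, and hence equals $\Ll$. Since $\Ll$ has infinitely many plaques in some box, the areas tend to infinity. This proves Theorem \ref{thm:closing}. \qed

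\section{A convergence result without area bounds}\label{sec:limit}

Here we prove the first assertion of Theorem \ref{thm:main}. For $n=2$ see also \cite{CKM17,CF20}. The removal of singularities follows the pattern of \cite{MPR16}, with Theorem \ref{thm:flat}(b) as input.

\subsection{The limit away from finitely many points}
No $M_k$ contains $p$ disjoint open sets with $\lambda_1<-\mu$. By a diagonal argument we may pass to a subsequence and find a set $\Yy$, with $|\Yy|\leq p-1$, that has two properties.
\begin{itemize}
\item Each $x\notin\Yy$ has a neighbourhood in which $\lambda_1(M_k)\geq-\mu$ for large $k$.
\item Each $y\in\Yy$ has a ball $B_{r_0}(y)$ such that, for every $r>0$, the same inequality holds in $B_{r_0}(y)\setminus\overline{B_r(y)}$ for large $k$.
\end{itemize}
Indeed, $p$ points violating the first property would give $p$ disjoint sets as above. Failure of the second would give arbitrarily many disjoint annuli.

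In small balls the $M_k$ are two-sided. By \eqref{eq:curv}, their curvature is locally bounded away from $\Yy$. So a subsequence converges to a minimal lamination $\Ll_0$ of $\Nn\setminus\Yy$ \cite[Appendix B]{CM04}. A limit leaf tangent to $\de\Nn$ would lie in $\de\Nn$ by the maximum principle. It would then fill a component of $\de\Nn\setminus\Yy$, contrary to $(\mathbf C)$. Hence the leaves are proper and orthogonal to $\de\Nn$. If $p=1$ then $\Yy=\emptyset$, and we are done for all $n\leq6$.

\subsection{Removal of singularities}
Let $n\leq5$ and $y\in\Yy$. It suffices to bound the curvature of $\Ll_0$ near $y$, for then $\Ll=\overline{\Ll_0}$ is a lamination. Let $r$ be the Euclidean distance from $y$ in normal coordinates, or in Fermi coordinates if $y\in\de\Nn$.

In $B_{r_0}(y)\setminus\{y\}$, the universal covers of the leaves satisfy $\lambda_1\geq-\mu$. So $r|A|\leq C$ by \eqref{eq:curv}. Blow-ups of the leaves at $y$ are flat by Theorem \ref{thm:flat}(b). Hence $r|A|\to0$ uniformly as $r\to0$.

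Put $F=r^2/2$. For small $r_1$, the Hessian of $F$ on the leaves in $\{0<r<r_1\}$ is at least $\frac9{10}g$. Moreover, the gradient of $F$ on a leaf is tangent to its free boundary. Let $\Lambda$ be a component of a leaf in this region.

Suppose first that $F|_\Lambda$ has a critical point. It is a non-degenerate minimum, and the ascending gradient lines from it sweep out all of $\Lambda$. Thus $\Lambda$ is a disc or half-disc that stays away from $y$. Then \eqref{eq:curv} gives $|A|\leq C/r_1$ on $\Lambda\cap\{r<r_1/2\}$.

Suppose now that there is no critical point. Then $|\nabla F|\geq r/4$ on $\Lambda$. Otherwise, by convexity, a descending gradient line would converge to a critical point within length $r/3$. So $\Lambda$ is a product $\Gamma\times(0,r_1)$ with connected level sets, and all its blow-ups are planes or half-planes through the origin. Those obtained at the same sequence of scales cannot cross, so they coincide. Hence each small level set is a connected embedded multi-valued graph over an equator or half-equator. Either it is single-valued, or $n=2$ and it is an infinite monotone spiral.

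In the single-valued case, $\Lambda\cup\{y\}$ is stationary. Its density at $y$ is one, or one half if $\Lambda$ has free boundary. It is smooth by the theorems of Allard \cite{All72} and Gr\"uter--Jost \cite{GJ86}, applied in an extension of $\Nn$ if necessary. As before, it is not tangent to $\de\Nn$. There is at most one such component, since two of them would touch only at $y$, against the strong maximum principle.

In the spiral case, the two ends of the spiral accumulate on two distinct closed curves. These lie in components that are limits of $\Lambda$, so $|\nabla F|\geq r/4$ on them too. They are two distinct single-valued components, which we have just excluded. The curvature of $\Ll_0$ is therefore bounded near $y$. \qed

\section{Degeneration analysis and proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M_k\to\Ll$ as in Section \ref{sec:limit}, and write $|M_k|$ for the area. If the areas are bounded along a subsequence, Theorem \ref{thm:acs} gives i) or ii). So assume $|M_k|\to\infty$.

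In each box away from $\Yy$, the counting measures of $M_k$ on the fibres, divided by $|M_k|$, are bounded. They subconverge to a transverse measure $\nu$. Punctured balls and half-balls are connected, so $\nu$ extends to boxes containing points of $\Yy$. The monotonicity formula \cite[Subsection 2.4]{ACS18} gives $|M_k\cap B_r(y)|\leq Cr^n|M_k|$. Thus at least half of the area stays outside a fixed neighbourhood of $\Yy$, and $\nu\neq0$. There are three cases.

\medskip
\noindent\textbf{The case where $\spt\nu$ has a compact leaf $\Sigma$.}
We show that $\Sigma$ is stable. By Lemma \ref{lem:measure}(a), we may assume that it is isolated in $\spt\nu$, and hence is an atom. Lift $M_k$ to a neighbourhood $\widetilde\Sigma\times(-s_0,s_0)$ in which $\nu$ is concentrated on $\widetilde\Sigma$. Let $\phi$ be a smooth function on $\widetilde\Sigma$ vanishing near $\Yy$. Let $\chi(s)$ be a cut-off with $\chi=1$ near $0$, and let $\beta$ be a cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

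Over the support of $\phi$, let $w$ be the fibre distance from a sheet $z$ of $M_k$ to the next sheet above it. By \eqref{eq:harnack}, applied to these sheets, $|Dw|\leq Cw$ and $\Hh'(z)w=O(w^2)$. Also $w$ satisfies the Neumann condition. So, for small $\sigma>0$, the positive function $w$ is a supersolution of $\Hh'(z)+C\sigma$ on $\{w<2\sigma\}$. It follows that the second variation of $M_k$ along $\psi\xi$, where $\psi=\phi\,\chi\,\beta(w/\sigma)$, is at least $-C\sigma\int\psi^2$.

The gradient of $\psi$ is bounded. On each fibre only $O(1/\sigma)$ sheets have $w\geq\sigma$ or no successor. Divide by $|M_k|$, let $k\to\infty$, and then let $\sigma\to0$. We find that the second variation of $\widetilde\Sigma$ along $\phi\xi$ is non-negative. Points have zero capacity for $n\geq2$, so $\Sigma$ is stable and ii) holds.

\medskip
\noindent\textbf{The case where $\spt\nu=\Nn$ and no leaf is compact.}
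Let $\hat\Nn$ be $\Nn$ if $\xi$ is orientable, and otherwise the double cover that orients $\xi$, with involution $\iota$. The local primitives of $\nu$ along the oriented fibres are continuous and differ by constants. They define a class in $H^1(\hat\Nn;\R)$. This class is non-zero, since a continuous function on a compact space cannot increase strictly along every orbit of a flow. If $\hat\Nn\neq\Nn$, the class is odd under $\iota$. So there is a non-zero integral class, odd in the latter case.

Minimise area among the cooriented relative cycles dual to this class. Since $n\leq6$, a minimiser $T$ is a smooth, two-sided, stable, properly embedded free boundary minimal hypersurface, possibly with multiplicities \cite{Fed69,Gru87}. If $\hat\Nn=\Nn$, then ii) holds. Otherwise $-\iota_\#T$ is a minimiser in the same class. By the usual cut-and-paste argument in codimension one, it cannot cross $T$. So the components of $T$ and $\iota(T)$ are pairwise disjoint or equal. A component of $T$ then projects to a stable element of $\Mm(g)$, and again ii) holds.

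\medskip
\noindent\textbf{The remaining case.}
Now $\spt\nu\neq\Nn$ has no compact leaf, and Theorem \ref{thm:closing} gives iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:comp}]
Robust instability excludes ii) and iii), so $\Mm_p(\mu)$ is compact. In particular the areas are bounded. The last assertion then follows from \cite[Corollary 8]{ACS18}, or from \cite{ACS16} if $\de\Nn=\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ric}]
We check that $g$ is robustly unstable. Suppose that $\Sigma\in\Mm(e^{2f}g)$ is stable and $\|f\|_{C^2}\leq\eps$. The mean curvature of $\Sigma$ with respect to $g$ is at most $C\eps$.

In case i), testing stability with the constant function on $\widetilde\Sigma$ gives $c|\de\Sigma|\leq C\eps|\Sigma|$. There is no closed embedded minimal hypersurface in $(\Nn,g)$ \cite{FL14}. By White's theorem \cite[Theorem 2.1]{Whi09}, every compact hypersurface then satisfies $|\Sigma|\leq C(|\de\Sigma|+\int_\Sigma|H|)$. For small $\eps$, these inequalities are incompatible.

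In case ii), the same test function gives $c|\Sigma|\leq C\eps|\de\Sigma|$. The first variation formula, applied to an extension of the outer normal of $\de\Nn$, gives $|\de\Sigma|\leq C|\Sigma|$. This is again impossible for small $\eps$.
\end{proof}

\end{document}
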